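\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}
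\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sing}{Sing}

\title[Higher normality in small codimension]
{The double point formula and higher normality in small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Small codimension, $k$-normality, double point formula, normal
bundle, Max Noether's theorem, tangencies, branched coverings}
\subjclass[2020]{14M07, 14N05, 14N15, 14C20, 14E20}

\begin{document}

\begin{abstract}
We show that a smooth variety $X \subset \PP^N$ whose dimension exceeds its
codimension is $k$-normal for all $k$ up to a constant times the least degree
of a hypersurface containing $X$. The order of this bound is optimal, and
singularities of high enough codimension are allowed.

The result follows from a theorem of Max Noether type: every pencil of small
degree on $X$ is cut out by a pencil of hypersurfaces, up to a small fixed part.
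\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth plane curve $C \subset \PP^2_{\CC}$ of degree $d \geq 4$ has two
classical properties, both saying that linear series on $C$ come from the plane.

First, $C$ is {\bf $k$-normal} for every $k$:
$$ (I) \quad H^0(\PP^2, \hol(k)) \ra H^0(C, \hol_C(k)) \ \text{ is surjective.}$$
Second, there is the theorem of Max Noether (see \cite{Ha86}):
$$ (II) \quad \text{a pencil on $C$ has degree $\geq d-1$, with equality only
if it is cut by lines.}$$

Both fail for space curves, because every curve embeds in $\PP^3$. More
generally, smooth varieties of dimension $n$ in $\PP^{2n+1}$ are subject to no
restriction. A further projection to $\PP^{2n}$ usually creates improper double
points, which are counted by the double point formula, and it is here that
restrictions begin. Severi \cite{Se01} proved that the projected Veronese
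surface is the only smooth surface in $\PP^4$ which is not $1$-normal.
Catanese and Oguiso \cite{CO19} extended the double point formula to varieties
with isolated singularities, and determined in this way the canonical models
which are canonically embedded in $\PP^4$.

Let now $X \subset \PP^N$ be smooth, of dimension $n$ and codimension $c$.
Confirming a conjecture of Hartshorne \cite{Ha74}, Zak \cite{Za93} showed that
$X$ is $1$-normal if $n > 2(c-1)$. A conjecture due to Peskine and Van de Ven
in codimension two, and to Zak in general, predicts that $X$ is $k$-normal if
$n > (k+1)(c-1)$. Results in this direction are found in \cite{PLS87},
\cite{Ei88}, \cite{AO90}, \cite{Br00}, \cite{LR01}. Like the conjecture, they
require the dimension to grow with $k$.

Our purpose is to extend (I) and (II) to the whole range $n > c$, that is,
$N \leq 2n-1$, with no relation between $n$ and $k$. The degrees which can be
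reached are governed by another invariant.

\begin{defin}
An irreducible complex variety $X \subset \PP^N$, of dimension $n$ and
codimension $c \geq 1$, has {\bf small codimension} if $n > c$ and the general
linear section of $X$ of dimension $c+1$ is smooth.

Its {\bf initial degree} $s = s(X)$ is the least degree of a hypersurface
containing $X$.
\end{defin}

Thus $X$ may be any smooth variety with $n \geq c+1$, or any variety with
isolated singularities and $n \geq c+2$. The extension of (I) is the following.

\begin{theorem}\label{normal}
There is a constant $\eps > 0$, depending only on $N$, with the following
property. If $X \subset \PP^N$ has small codimension and
$0 \leq k \leq \eps\, s(X)$, then every section of $\hol_X(k)$ over the smooth
locus of $X$ is the restriction of a form of degree $k$.

In particular, a smooth $n$-fold in $\PP^N$, $N \leq 2n-1$, which is not
$k$-normal lies on a hypersurface of degree less than $k/\eps$.
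\end{theorem}

In other words, the deficiency module $\bigoplus_k H^1(\sI_X(k))$ cannot begin
much earlier than the ideal of $X$. The linear dependence on $s$ is optimal,
$s$ cannot be replaced by a function tending to infinity with the degree, and
the statement is false for $N = 2n+1$ (Section 6).

To extend (II), let $d$ be the degree of $X$. Define the {\bf height} $h(w)$ of
a rational function $w$ on $X$ as the degree of its polar divisor, divided by $d$.

\begin{theorem}\label{noether}
There are constants $\eps, C > 0$, depending only on $N$, with the following
property. Let $X \subset \PP^N$ have small codimension, and let $w$ be a
rational function on $X$ of height $h \leq \eps s$. Then $w$ is the restriction
of a quotient $P/Q$ of coprime forms of some degree $q$, and
$$ h \leq q \leq h + C\, \frac{h^2}{s}. $$
\end{theorem}

For instance, if $s$ is large, then every pencil on $X$ has degree at least
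$(1 - C/s)\,d$, and the pencils without fixed part of degree at most $3d/2$ are
cut out by hyperplanes.

Both theorems rest on a Bertini type statement which holds for \emph{every}
hypersurface. Let $\sN$ be the normal bundle of the smooth locus of $X$, and let
$\ga$ be the degree of $c_{c-1}(\sN)$ on a general linear section of dimension
$c-1$. We shall see that $d^2/\ga$ has the same order of magnitude as $s$.

\begin{theorem}\label{bertini}
Let $X \subset \PP^N$ have small codimension. Let $Q$ be an irreducible form of
degree $q$ not vanishing on $X$, and let $P$ be a form of degree $p \geq 0$ not
divisible by $Q$. Let $D'$ be the part of the divisor $\Div(Q|_X)$ which
consists of the components that are multiple or lie in $\{P=0\}$, taken with
their multiplicities. Then
$$ \deg D' \leq \frac{(p+3q)\,\ga}{d^2} \cdot qd .$$
\end{theorem}

So a hypersurface of degree much smaller than $s$ is transversal to $X$ along
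most of their intersection. For $q=1$ one should compare Zak's theorem on
tangencies, by which all hyperplane sections of a smooth nondegenerate $X$ with
$n>c$ are reduced.

The invariant $\ga$ also gives a numerical form of Theorem \ref{normal}, with a
constant independent of the dimension.

\begin{corollary}\label{numerical}
There is $\eps_c > 0$, depending only on $c$, such that a variety of small
codimension $c$ is $k$-normal for $0 \leq k \leq \eps_c\, d^2/\ga$. For $c=2$
and sectional genus $\pi$, this range is $0 \leq k \leq \eps_2\, d^2/(2\pi-2+4d)$.
\end{corollary}

The paper is organized as follows. In Section 2 we deduce from the double point
formula that the product of the Harder--Narasimhan slopes of $\sN$ is comparable
to $d$. In Section 3 this yields an equation of \emph{bounded} degree in $w$ for
every rational function $w$ on $X$. Theorem \ref{bertini} is proved in Section 4.
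In Section 5 we use it to show that the equation is linear when $w$ has small
height, and the main theorems follow.

Several ideas come from earlier work. Counting sections on the infinitesimal
neighbourhoods of $X$ in order to prove algebraicity goes back to Hartshorne
\cite{Ha68}, and was developed by Bost \cite{Bo01}. A count by
Harder--Narasimhan slopes, close to Lemma \ref{count}, is used by Fedorov
\cite[Section 5]{Fe26}. The slopes play for us the role of the degrees of the
equations in the work of Chardin and Philippon \cite{CP99}. Lemma \ref{skoda} is
a variant of the Waldschmidt--Skoda inequality, with the vanishing theorem proof
originating in \cite{EV83}. Positivity on the projectivized normal bundle is
exploited in codimension two in \cite{EFG05}, following \cite{EP89}. Finally,
the model for Theorem \ref{noether} is the theorem of Hironaka and Matsumura
\cite{HM68}, by which formal rational functions along $X$ are rational functions
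on $\PP^N$. We obtain the same conclusion for functions given on $X$ alone.

Two limitations should be stated. We have not tried to compute the constants,
and they are small, so we neither recover Zak's theorem nor settle the conjecture
recalled above. Moreover, the borderline case $N = 2n$ remains open here
(Problem \ref{border}).

\section{The double point formula and the slopes of the normal bundle}

Until the end of Section 5, $X \subset \PP := \PP^N$ has small codimension. We
write $U$ for its smooth locus and $H$ for the hyperplane class. The complement
of $U$ has codimension at least $c+2$. By the Euler sequence, $\sN(-1)$ is a
quotient of $\hol_U^{N+1}$.

The notation $A \lesssim B$ means $A \leq CB$ for a constant $C$ depending only
on $N$. We use freely that Chern classes of globally generated bundles, and
their products, have non-negative degree on effective cycles
\cite[Example 12.1.7]{Fu98}.

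For $j \leq c$, let $\ga_j$ be the degree of $c_j(\sN)$ on a general linear
section of $X$ of dimension $j$. Thus $\ga = \ga_{c-1}$. The section of
dimension $c$ is a smooth subvariety of $\PP^{2c}$, so the double point formula
\cite[Theorem 9.3]{Fu98}, with no double points, reads
$$ (DP) \qquad \ga_c = d^2 .$$

We normalize the {\bf slope} of a torsion free sheaf $\sG$ on $U$ as
$\deg \sG/(d \cdot \operatorname{rk} \sG)$, so that $\hol(1)$ has slope $1$. We
use the same normalization on curves. Let
$$ 1 \leq \mu_1 \leq \dots \leq \mu_c $$
be the slopes of the Harder--Narasimhan filtration of $\sN$, each repeated
according to its rank. The filtration is taken on the normalization of $X$, in
which $U$ has a complement of codimension at least two.

By Flenner's restriction theorem \cite{Fl84}, there is an integer $m \geq 1$ such
that $n-1$ general members of $|mH|$ on the normalization cut a smooth projective
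curve $C_0 \subset U$ on which the graded pieces of this filtration remain
semistable. The integer $m$ depends on $X$, but it will disappear in the limits
taken below.

\begin{lemma}\label{count}
Let $L$ be a line bundle on $U$ of slope at most $t$, where $t \geq 0$, and let
$0 < J \leq \infty$. Then
$$ \sum_{0 \leq j < J} h^0(U, S^j\sN^\vee \otimes L) \leq
d\,(t+m)^n \Big(\min\Big\{J, \frac{t}{\mu_1}\Big\} + 1\Big)
\prod_{i=2}^c \Big(\frac{t}{\mu_i} + 1\Big).$$
\end{lemma}

\begin{proof}
Let $\sG$ be a vector bundle on $U$. Filtering its sections by their order of
vanishing along the successive divisors which cut $C_0$, we get
$$ h^0(U,\sG) \leq \sum_{b \in \NN^{n-1}} h^0\big(C_0, \sG(-m|b|)\big). $$
Consider a semistable bundle on $C_0$ of rank $\rho$ and slope $\tau \leq t$,
occurring in a filtration of $\sG|_{C_0}$. It contributes nothing to this sum if
$\tau < 0$. Otherwise it contributes to at most $(t/m+1)^{n-1}$ terms, and to
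each of them at most $\rho\,(t\, m^{n-1} d + 1)$. Its total contribution is
therefore at most $\rho\, d\, (t+m)^n$.

In characteristic zero, symmetric powers and tensor products of semistable
bundles are semistable. Hence $S^j\sN^\vee \otimes L$ has on $C_0$ a filtration
with semistable quotients. Their slopes, repeated according to rank, are the
numbers $\operatorname{slope}(L) - \sum a_i\mu_i$ with $a \in \NN^c$ and $|a|=j$.
Such a number is negative unless $a_i \leq t/\mu_i$ for all $i$, and we have
$a_1 \leq j < J$. Counting the remaining vectors $a$ gives the lemma.
\end{proof}

\begin{lemma}\label{chern}
For $0 \leq j \leq c$ we have
$\ga_j \lesssim d\, \mu_c \mu_{c-1} \cdots \mu_{c-j+1}$.
\end{lemma}

\begin{proof}
We first construct torsion free quotients
$$ \sN = \sQ_c \ra \sQ_{c-1} \ra \dots \ra \sQ_0 = 0, \qquad
\operatorname{rk}\sQ_i = i, \qquad \deg \sQ_i \lesssim d\mu_i .$$
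Let $\sA \ra \sB$ be two consecutive quotients of $\sN$ by terms of its
Harder--Narasimhan filtration, of ranks $a > b \geq 0$, and let $\sK$ be the
kernel. Then $\mu_{b+1} = \dots = \mu_a$, and both $\sA$ and $\sB$ have degree at
most $cd\mu_a$. Outside codimension two these sheaves are locally free, and
$\sK \otimes \det\sB$ is a quotient of the globally generated bundle
$\Lambda^{b+1}\sA$. So there is an injection
$((\det\sB)^{-1})^{\oplus (a-b)} \ra \sK$. For $b < i \leq a$, let $\sQ_i$ be the
quotient of $\sA$ by the saturation of the first $a-i$ summands. Then
$\deg\sQ_i \leq \deg\sA + (a-i)\deg\sB \lesssim d\mu_i$, as required.

The $\sQ_i(-1)$ are quotients of $\hol^{N+1}$, so they define a rational map from
$X$ to a flag variety. Resolve the singularities of $X$ and of this map. On the
resolution we obtain a chain of surjections of globally generated vector bundles,
again denoted by $\sQ_i$. The classes $L_i := c_1(\sQ_i)$ are globally generated,
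$L_i H^{n-1} \lesssim d\mu_i$, and $\ga_j = c_j(\sQ_c)H^{n-j}$.

The kernel of $\sQ_i \ra \sQ_{i-1}$ is a line bundle of class $L_i - L_{i-1}$.
Hence, for every product $A$ of $n-j$ globally generated divisor classes,
\begin{align*}
c_j(\sQ_i)A &= c_j(\sQ_{i-1})A + (L_i - L_{i-1})\,c_{j-1}(\sQ_{i-1})A \\
&\leq c_j(\sQ_{i-1})A + c_{j-1}(\sQ_{i-1})L_iA .
\end{align*}
By induction on $i$, we get $\ga_j \leq \sum_{|I|=j} H^{n-j}\prod_{i\in I}L_i$.

The class $D := \sum_i L_i/\mu_i$ is nef and $DH^{n-1} \lesssim d$. The
Khovanskii--Teissier inequalities \cite[Section 1.6]{La04} give
$D^jH^{n-j} \leq (DH^{n-1})^j/d^{j-1} \lesssim d$. Therefore
$H^{n-j}\prod_{i \in I}L_i \lesssim d \prod_{i\in I}\mu_i$ whenever $|I|=j$.
\end{proof}

The next lemma trades multiplicity for degree. It is important that its bounds
contain no additive constant.

\begin{lemma}\label{skoda}
Let $Z \subset \PP \times \PP^1$ be irreducible of codimension $\rho$. Suppose
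that a nonzero form $G$ of bidegree $(A,B)$ has multiplicity at least $J>0$ along
$Z$. Then $Z$ lies on the zero locus of a nonzero form of bidegree $(a,b)$, with
$a \leq \rho A/J$ and $b \leq \rho B/J$.
\end{lemma}

\begin{proof}
Rounding $J$ up, we may assume that it is an integer. Let $\sJ$ be the multiplier
ideal of $(\rho/J)\Div(G)$. This divisor has multiplicity at least $\rho$ along
$Z$, so $\sJ \subset \sI_Z$ \cite[Section 9.3]{La04}.

Put $a_0 = \lfloor \rho A/J \rfloor$ and $b_0 = \lfloor \rho B/J\rfloor$. By
Nadel's vanishing theorem \cite[Theorem 9.4.8]{La04}, the sheaf $\sJ(a,b)$ has no
higher cohomology for $a \geq a_0 - N$ and $b \geq b_0-1$. Its Euler
characteristic is a nonzero polynomial, of degree at most $N$ in $a$ and at most
$1$ in $b$. It is therefore nonzero for some $a \in [a_0-N,a_0]$ and
$b \in \{b_0-1,b_0\}$, and then $\sJ(a,b)$ has a nonzero section.
\end{proof}

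\begin{prop}\label{slopes}
We have
$$ (1)\ \ d \lesssim \mu_1\cdots\mu_c \lesssim d, \qquad
(2)\ \ s \lesssim \mu_1, \qquad (3)\ \ \frac{\ga}{d^2} \lesssim \frac{1}{s}. $$
\end{prop}

\begin{proof}
The first inequality in (1) is Lemma \ref{chern} for $j=c$, combined with $(DP)$.

Filter the forms of degree $t$ by their order of vanishing along $X$. The $j$-th
graded piece injects into $H^0(U,S^j\sN^\vee(t))$. Applying Lemma \ref{count}
with $J=\infty$ and letting $t \ra \infty$, we get
$1/N! \leq d/(\mu_1\cdots\mu_c)$. This completes (1).

Now take $J = \kappa t/\mu_1$, with $0<\kappa<1$. By Lemma \ref{count} and (1),
for $t$ large, vanishing to order at least $J$ along $X$ imposes
$\lesssim \kappa t^N$ conditions on forms of degree $t$. If $\kappa$ is small
enough, in terms of $N$ only, a nonzero form satisfies these conditions.
Lemma \ref{skoda}, applied to $X \times \PP^1$ with $B=0$, gives
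$s \leq c\mu_1/\kappa$. This is (2).

Finally $\ga \lesssim d\mu_2\cdots\mu_c \lesssim d^2/\mu_1 \lesssim d^2/s$, by
Lemma \ref{chern}, (1) and (2).
\end{proof}

\section{Equations for rational functions}

In this section we apply the same count to the graph of a rational function.

\begin{prop}\label{equation}
Let $w$ be a rational function on $X$. Then the graph of $w$ in
$\PP \times \PP^1$ lies on the zero locus of an irreducible form $F(x,u)$ of
bidegree $(a,e)$, where
$$ a \lesssim h(w), \qquad e \lesssim 1 .$$
\end{prop}

\begin{proof}
If $w$ is constant, take $F = u - w$. Otherwise $h := h(w) > 0$. Let
$U_0 \subset U$ be the open set on which $w$ is a morphism to $\PP^1$. Its
complement has codimension at least two, so line bundles on $U_0$ extend to $U$,
and so do sections of vector bundles defined on $U$. The extension of
$w^*\hol(1)$ has slope $h$.

The normal bundle $\sN_w$ of the graph of $w|_{U_0}$ fits into an exact sequence
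$$ 0 \ra \sN^\vee \ra \sN_w^\vee \ra w^*\hol(-2) \ra 0 .$$
Take $B$ large, and put $A = \lceil Bh \rceil$ and $J = \kappa B$. Filter the
forms of bidegree $(A,B)$ by their order of vanishing along the graph. The $l$-th
graded piece injects into the sections of
$S^l\sN_w^\vee \otimes \hol(A) \otimes w^*\hol(B)$, and this bundle is filtered by
$$ S^j\sN^\vee \otimes L_i, \qquad L_i := \hol(A) \otimes w^*\hol(B-2i),
\qquad i+j = l .$$
Each $L_i$ has slope at most $t := A + Bh \leq 2Bh+1$. By Lemma \ref{count} and
Proposition \ref{slopes}(1), for $B$ large and for every $i \geq 0$,
$$ \sum_{j \geq 0} h^0(U, S^j\sN^\vee \otimes L_i) \lesssim (Bh)^N .$$
If $l < J$, then $i < J$. So vanishing to order at least $J$ along the graph
imposes $\lesssim \kappa B (Bh)^N$ conditions.

The space of forms of bidegree $(A,B)$ has dimension at least $B(Bh)^N/N!$. Hence,
if $\kappa$ is small enough in terms of $N$, a nonzero form satisfies the
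conditions. The graph has codimension $c+1$, so by Lemma \ref{skoda} it lies on
a form of bidegree at most $(2(c+1)h/\kappa,\ (c+1)/\kappa)$. Let $F$ be an
irreducible factor of this form which vanishes on the graph.
\end{proof}

\section{Hypersurface sections}

In this section we prove Theorem \ref{bertini}. We may cut $X$ with a general
linear space of dimension $2c+1$. By Bertini's theorem this preserves $d$, $\ga$,
the hypotheses on $Q$ and $P$, and the degrees and multiplicities of the
components of $\Div(Q|_X)$.

So we assume in this section that {\bf $X$ is smooth of dimension $c+1$}. The
self-intersection formula \cite[Corollary 6.3]{Fu98} gives $c_c(\sN) = dH^c$.
Since divisors on $X$ have dimension $c$, we obtain
\begin{equation}\label{key}
c_c(\sN) \cdot \Ga = d \cdot \deg\Ga \quad \text{for every divisor } \Ga
\text{ on } X.
\end{equation}
This is the essential use of the hypothesis $n > c$.

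Let $\varpi : \PP(\sN) \ra X$ be the bundle of lines in $\sN$, with its
tautological sequence
$$ 0 \ra \hol(-1) \ra \varpi^*\sN \ra \sT \ra 0. $$
Put $\zeta := c_1(\hol(1))$ and $\theta := c_{c-1}(\sT)$. The bundle $\sT$ is
globally generated, so $\theta^2$ is non-negative on effective cycles of
dimension $2c-2$. For a prime divisor $\Ga \subset X$, put
$E_\Ga := \varpi^{-1}(\Ga)$, which has dimension $2c-1$.

\begin{lemma}\label{theta}
Let $\Ga \subset X$ be a prime divisor and let $M$ be a line bundle on $X$. Then
\begin{enumerate}
\item $-\zeta\,\theta^2 \cdot E_\Ga = d \cdot \deg\Ga$;
\item $M\,\theta^2 \cdot E_\Ga = M\, c_{c-1}(\sN) \cdot \Ga$;
\item if there is a nonzero map $\sN|_\Ga \ra M|_\Ga$, then
$d \cdot \deg\Ga \leq M\, c_{c-1}(\sN) \cdot \Ga$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tautological sequence gives
$\theta = \sum_{i=0}^{c-1}\zeta^i c_{c-1-i}(\sN)$ and $-\zeta\theta = c_c(\sN)$.
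Hence $\varpi_*\theta = 1$ and $\varpi_*(-\zeta\theta^2) = c_c(\sN)$, so that (1)
follows from \eqref{key}. Moreover
$$ \theta^2 = \theta\, c_{c-1}(\sN) -
c_c(\sN)\sum_{i=1}^{c-1}\zeta^{i-1}c_{c-1-i}(\sN). $$
The last sum has degree at most $c-2$ in $\zeta$. Thus
$\varpi_*(\theta^2) = c_{c-1}(\sN)$, which is (2).

A map as in (3) gives a nonzero section of $\hol(1)\otimes M$ on $E_\Ga$.
Therefore $(\zeta + M)\,\theta^2 \cdot E_\Ga \geq 0$, and we apply (1) and (2).
\end{proof}

Write $D := \Div(Q|_X) = \sum_i m_i\Ga_i$, and $E_i := E_{\Ga_i}$.

\begin{lemma}\label{vanish}
Let $P_1$ be a form of degree $p_1$ not divisible by $Q$, and let $l \geq 1$.
Let $I$ be the set of those $i$ for which $P_1|_X$ vanishes to order at least
$m_i/l$ along $\Ga_i$. Then
$$ d \sum_{i \in I} m_i\deg\Ga_i \leq l\, p_1\, q\, \ga .$$
\end{lemma}

\begin{proof}
Let $V := \{Q=0\}$, an integral hypersurface. The scheme $D = X \cap V$ is
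regularly embedded in $V$, with normal bundle $\sN|_D$. Let $V' \ra V$ be the
blow up along $D$. Its exceptional divisor is $E = \PP(\sN|_D)$, and
$$ [E] = \sum_i m_i[E_i], \qquad \hol_{V'}(E)|_E = \hol(-1). $$
The form $P_1$ defines an effective Cartier divisor on $V'$. Write its cycle as
$\sum_i n_i[E_i] + D_1$, where $D_1$ is effective and has no component in $E$.
The intersection of Cartier divisors is commutative \cite[Theorem 2.4]{Fu98}, so
in the Chow group of $E$ we have
$$ -\sum_i n_i\,\zeta\cdot[E_i] + E\cdot D_1 = p_1 H \cdot \sum_i m_i[E_i]. $$
The cycle $E \cdot D_1$ is effective. Multiplying by $\theta^2$ and using
Lemma \ref{theta}, we obtain
$$ d\sum_i n_i\deg\Ga_i \leq p_1\, H\, c_{c-1}(\sN)\cdot D = p_1\, q\, \ga. $$
If $i \in I$, then $P_1^l$ lies in the ideal of $D$ in $V$ at the generic point
of $\Ga_i$. It then lies in the ideal of $E$ at the generic point of $E_i$, and
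so $l\, n_i \geq m_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bertini}]
By Euler's formula, the partial derivatives of $Q$ do not all vanish on $X$. Let
$Z$ be the largest effective divisor on $X$ along which they all vanish, and let
$l_i$ be the multiplicity of $\Ga_i$ in $Z$. The partial derivatives define a map
$$ \lambda : \hol_X^{N+1} \ra \hol_X(q-1)(-Z), $$
whose restriction to every prime divisor of $X$ is nonzero. We divide the
components of $D'$ into three types.

\smallskip
Type I: $m_i=1$ and $\Ga_i \subset \{P=0\}$. By Lemma \ref{vanish} with $P_1=P$
and $l=1$, these components contribute at most $pq\ga$ to $d\cdot\deg D'$.

\smallskip
Type II: $m_i \geq 2$ and $l_i \geq m_i-1$. Then $l_i \geq m_i/2$. Apply
Lemma \ref{vanish} with $l=2$ to a nonzero partial derivative $P_1$ of $Q$. These
components contribute at most $2(q-1)q\ga$.

\smallskip
Type III: $l_i < m_i-1$. The kernel of $\hol_X^{N+1} \ra \sN(-1)$ consists of the
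directions tangent to the affine cone over $X$. The derivative of $Q$ in such a
direction vanishes along $\Ga_i$ to order at least $m_i-1 > l_i$. Hence
$\lambda|_{\Ga_i}$ factors through $\sN(-1)|_{\Ga_i}$. Put $M := \hol_X(q)(-Z)$.
By Lemma \ref{theta}(3),
$$ d\cdot\deg\Ga_i \leq M\, c_{c-1}(\sN)\cdot\Ga_i .$$
The right hand side is non-negative for every component of $D$, whatever its
type, because $M|_{\Ga_i}$ has a nonzero section. So the components of type III
contribute at most
$$ M\, c_{c-1}(\sN)\cdot D = q\,(qH - Z)\, H\, c_{c-1}(\sN) \leq q^2\ga. $$

Adding the three contributions, we find $d\cdot\deg D' \leq (p+3q)\,q\ga$.
\end{proof}

We record a converse to Proposition \ref{slopes}(3). Let $f$ be an equation of
$X$ of the least degree $s$. Its partial derivatives do not all vanish on $X$, so
they give a nonzero map $\sN \ra \hol_X(s)$. Applying Lemma \ref{theta}(3) to a
general hyperplane section $\Ga$, we get
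\begin{equation}\label{converse}
d^2/\ga \leq s .
\end{equation}

\section{Branched coverings and the proofs of the main theorems}

We return to an arbitrary variety $X$ of small codimension. The equation of
Proposition \ref{equation} defines a branched covering of $\PP$ which has a
section over $X$. We first show that such a covering must have a large branch
divisor.

\begin{prop}\label{cover}
There is $\eps_0>0$, depending only on $N$, with the following property. Let
$\varphi : Y \ra \PP$ be a finite morphism of degree $e \geq 2$, with $Y$ normal
and irreducible, and let $b$ be the degree of its reduced branch divisor. If
$eb \leq \eps_0 s$, then the inclusion $X \subset \PP$ does not lift to a
rational map $X \dashrightarrow Y$.
\end{prop}

\begin{proof}
Let $Q$ be the reduced equation of the branch divisor. By purity of the branch
locus, $\varphi$ is \'etale over $\{Q \neq 0\}$, and $b \geq 1$ because $\PP$ is
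simply connected. We take $\eps_0<1$, so that $Q$ does not vanish on $X$.

Suppose that a lifting $\iota$ exists. Since $\varphi$ is finite and $U$ is
smooth, $\iota$ is a morphism on $U$. Let $D''$ be the sum of the multiple
components of $\Div(Q|_X)$, taken with their multiplicities.

\smallskip
Step I) \emph{We have $\deg D''/d \lesssim b^2/s$.}

Write $Q = \prod_j Q_j$, with $Q_j$ irreducible of degree $q_j$. If a component
of $D''$ lies on $\{Q_j=0\}$, then it is either multiple in $\Div(Q_j|_X)$, or
contained in $\{Q/Q_j=0\}$. By Theorem \ref{bertini} and Proposition
\ref{slopes}(3),
$$ \frac{\deg D''}{d} \leq \sum_j (b+2q_j)\,q_j\,\frac{\ga}{d^2}
\leq 3b^2\,\frac{\ga}{d^2} \lesssim \frac{b^2}{s}. $$

\smallskip
Step II) \emph{If $x$ is a general point of a component of $\Div(Q|_X)$ of
multiplicity one, then $\varphi$ is \'etale at $\iota(x)$.}

Near $x$, a dehomogenization $z$ of $Q$ is a local coordinate both on $\PP$ and
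on $X$. Over a small polydisc, the normal covering $Y$ is branched only along
$\{z=0\}$, hence is a disjoint union of coverings $t^r = z$. The map $\iota$ sends
a connected neighbourhood of $x$ in $X$ into one of them. Then
$z|_X = (t\circ\iota)^r$, which forces $r=1$.

\smallskip
Step III) \emph{Let $R$ be the ramification divisor of $\varphi$. There is a
function $v \in \CC(Y)$ with $\Div(v) + R \geq 0$ which generates $\CC(Y)$ over
$\CC(\PP)$.}

Let $\tilde Y \ra Y$ be a resolution of singularities, and let
$\psi : \tilde Y \ra \PP$ be the composition with $\varphi$. By the vanishing
theorems of Grauert--Riemenschneider and Kawamata--Viehweg
\cite[Section 4.3]{La04}, we have $H^i(\PP,\psi_*\omega_{\tilde Y}(j)) = 0$ for
$i,j \geq 1$. Thus
$$ \psi_*\omega_{\tilde Y}(N+1) = \psi_*\hol_{\tilde Y}(K_{\tilde Y/\PP}) $$
is $0$-regular, hence globally generated. Its global sections are rational
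functions $v$ satisfying $\Div(v)+R \geq 0$ on $Y$, and they span $\CC(Y)$ over
$\CC(\PP)$. There are only finitely many intermediate fields, so a general section
lies in no proper one.

\smallskip
Step IV) \emph{The restriction $v_X := v \circ \iota$ has height
$\lesssim b^2/s$.}

The function $v$ is regular wherever $\varphi$ is \'etale, so $v_X$ is defined.
Since $R \leq \Div(\varphi^*Q)$ and $Y$ is normal, $Qv$ is a regular section of
$\varphi^*\hol(b)$. Hence the polar divisor of $v_X$ is at most $\Div(Q|_X)$. By
Step II it contains no component of multiplicity one of this divisor, so it is at
most $D''$. Now apply Step I.

\smallskip
Step V) \emph{Conclusion.}

Let $G(x,u)$ be the irreducible equation of $v$ over $\PP$. It has degree $e$ in
$u$. The coefficients of the characteristic polynomial of $Qv$ are forms of
degrees $b, 2b, \dots, eb$, so $G$ has degree at most $eb$ in $x$. Moreover $G$
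vanishes on the graph of $v_X$.

By Proposition \ref{equation} and Step IV, this graph also lies on an irreducible
form $F$, of degree $\lesssim b^2/s \leq b$ in $x$ and $\lesssim 1$ in $u$. If $F$
and $G$ were not proportional, their resultant with respect to $u$ would be a
nonzero form of degree $\lesssim eb$ vanishing on $X$. This is impossible if
$\eps_0$ is small.

So $G$ is proportional to $F$. Hence $e \lesssim 1$, and the discriminant of $G$
with respect to $u$ is a nonzero form of degree $\lesssim b^2/s$. Where it does
not vanish, $\{G=0\}$ is finite and \'etale over $\PP$, and therefore coincides
with $Y$. Thus $Q$ divides the discriminant, and $b \lesssim b^2/s$. This says
that $s \lesssim b$, which is a contradiction if $\eps_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noether}]
We may assume that $w$ is not constant. Let $F(x,u)$ be the equation given by
Proposition \ref{equation}, of bidegree $(a,e)$ with $a \lesssim h \leq \eps s$
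and $e \lesssim 1$. If $\eps$ is small, then $a<s$, and hence $e \geq 1$.

Suppose that $e \geq 2$, and let $Y$ be the normalization of $\PP$ in the function
field of $\{F=0\}$. The discriminant $\Delta$ of $F$ with respect to $u$ is a
nonzero form of degree $(2e-2)a \lesssim \eps s$. For $\eps$ small, it does not
vanish on $X$. Over $\{\Delta\neq0\}$, the variety $Y$ is \'etale and coincides
with $\{F=0\}$. Hence the graph of $w$ gives a lifting $X \dashrightarrow Y$, and
the branch divisor of $Y \ra \PP$ has degree $b \leq \deg\Delta$. For $\eps$
small we have $eb \leq \eps_0 s$, contradicting Proposition \ref{cover}.

Therefore $e=1$, that is, $F = Qu-P$, with $P$ and $Q$ coprime of degree
$q = a \lesssim h$. Since $q<s$, the form $Q$ does not vanish on $X$, and $w=P/Q$.
Clearly $h \leq q$.

Write $Q = \prod_j Q_j^{a_j}$, with $Q_j$ irreducible of degree $q_j$. The polar
divisor of $w$ differs from $\Div(Q|_X)$ only in components lying on $\{P=0\}$.
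By Theorem \ref{bertini} and Proposition \ref{slopes}(3),
$$ q - h \leq \sum_j a_j\,(q+3q_j)\,q_j\,\frac{\ga}{d^2}
\leq 4q^2\,\frac{\ga}{d^2} \lesssim \frac{h^2}{s}. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Let $g \in H^0(U,\hol(k))$, and let $\ell$ be a linear form not vanishing on $X$.
The function $g/\ell^k$ has height at most $k$. By Theorem \ref{noether} we can
write $g = P/Q$ on $X$, where $P$ and $Q$ are coprime forms of degrees
$\lesssim k$, and $Q$ does not vanish on $X$.

Suppose that $Q$ has an irreducible factor $Q_1$, of degree $q_1$. Since $g$ is
regular on $U$, the form $P$ vanishes on every component of $\Div(Q_1|_X)$. So in
Theorem \ref{bertini}, applied to $Q_1$ and $P$, we have $\deg D' = q_1d$. Together
with Proposition \ref{slopes}(3), this gives
$$ 1 \leq (\deg P + 3q_1)\,\frac{\ga}{d^2} \lesssim \frac{k}{s} \leq \eps, $$
which is impossible if $\eps$ is small. Hence $Q$ is constant and $g$ is the
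restriction of a form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{numerical}]
Let $\eps_c$ be the constant of Theorem \ref{normal} for $N=2c+1$. Choose general
linear sections $S = U_{c+1} \subset \dots \subset U_n = U$ of the smooth locus,
with $\dim U_j = j$. The variety $S \subset \PP^{2c+1}$ is smooth and projective,
and has the same $d$ and $\ga$ as $X$. By \eqref{converse} and Theorem
\ref{normal}, it is $k$-normal for $k \leq \eps_c d^2/\ga$.

We show by induction on $j$ and $k$ that, in this range, every section of
$\hol(k)$ on $U_j$ comes from a form. For $k<0$ there are no nonzero sections,
since a general point of $U_j$ lies on a projective curve in $U_j$. For
$k \geq 0$, subtract from the given section a form with the same restriction to
$U_{j-1}$. The difference is the linear equation of $U_{j-1}$ times a section of
$\hol(k-1)$, to which the induction applies.

For $c=2$, adjunction on a curve section gives $\ga = 2\pi-2+4d$.
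\end{proof}

\section{Examples and the borderline case}

\begin{example}
\emph{The order of the bound in Theorem \ref{normal} is optimal.}

Let $X_1 \subset \PP^7$ be an isomorphic projection of the Segre variety
$\PP^2\times\PP^2 \subset \PP^8$. It is nondegenerate and
$H^1(\sI_{X_1}(1)) \neq 0$. Let $f : \PP^7 \ra \PP^7$ be given by general forms of
degree $k$. Then $X_k := f^{-1}(X_1)$ is a smooth fourfold, and
$\sI_{X_k} = f^*\sI_{X_1}$.

The bundle $f_*\hol(t)$ is a direct sum of line bundles $\hol(j)$ with
$j \leq t/k$, and $\hol(1)$ is a summand of $f_*\hol(k)$. By the projection
formula, $H^1(\sI_{X_k})=0$, so that $X_k$ is connected. In the same way
$$ H^1(\sI_{X_k}(k)) \neq 0, \qquad H^0(\sI_{X_k}(t)) = 0 \ \text{ for } t<2k. $$
Thus $X_k$ is not $k$-normal, while $s(X_k) \geq 2k$.
\end{example}

\begin{example}
\emph{It is not enough that the degree be large.}

The Grassmannian of lines in $\PP^5$ has dimension $8$, and projects
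isomorphically from $\PP^{14}$ to $\PP^{13}$ \cite{Za93}. Its smooth sections by
hypersurfaces of degree at least two span $\PP^{14}$. They give smooth varieties
with $n=7$ and $N=2n-1$, of arbitrarily large degree, which are not $1$-normal.
They all lie on a fixed hypersurface, as Theorem \ref{normal} requires.
\end{example}

\begin{example}
\emph{The hypothesis of small codimension cannot be dropped.}

A general rational curve of degree $d \geq 4$ in $\PP^3$ is not $1$-normal. It
has maximal rank \cite{Hi81}, so its initial degree tends to infinity with $d$.
Thus Theorem \ref{normal} fails for $N=2n+1$. Cones over these curves show that,
even when $n>c$, some condition on the singular locus is needed.
\end{example}

Between $N \leq 2n-1$ and $N = 2n+1$ there remains the case of the double point
formula itself. Sections 2 and 3 use only a smooth linear section of dimension
$c$, so they apply to smooth $n$-folds in $\PP^{2n}$. What is missing is Theorem
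\ref{bertini}: divisors on $X$ then have dimension less than $c$, and
\eqref{key} is no longer available.

\begin{problem}\label{border}
Do Theorems \ref{normal} and \ref{noether} hold for smooth $n$-folds in
$\PP^{2n}$, in particular for smooth surfaces in $\PP^4$?
\end{problem}

\end{document}
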